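\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,cite}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}

\title[Positively curved families of spheres]{Positively curved families of spheres and exotic complex projective spaces}
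\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C21, 57R55}
\keywords{Positive sectional curvature, exotic complex projective space, sphere bundle, Gromoll map, Milnor--Munkres--Novikov pairing}

\begin{document}
\begin{abstract}
We prove that a bundle of spheres over a Euclidean space, with positively curved fibres and round near infinity, closes up to a manifold of positive sectional curvature. No condition is imposed on the structure group or on the variation of the fibre metric. As an application, every smooth manifold homeomorphic to \(\CP^6\) admits positive sectional curvature. There are four such manifolds, although there is no exotic twelve-sphere. We also obtain a positively curved exotic \(\CP^7\), and a graded group of positively curved homotopy spheres which is closed under all Milnor--Munkres--Novikov pairings.
\end{abstract}
\maketitle

\section{Introduction}

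The model spaces of positive sectional curvature are the spheres and the projective spaces. Their underlying topological manifolds often carry several smooth structures, and one would like to know how much of this variety the sign of the curvature can see.
\begin{quote}
\emph{Which smooth manifolds homeomorphic to a compact symmetric space of rank one admit positive sectional curvature?}
\end{quote}
In the simply connected case, the only known obstruction is Hitchin's \(\alpha\)-invariant, which already excludes positive scalar curvature~\cite{Hit}.

For spheres there has been rapid progress. He, Liu and Yau~\cite{HLY} constructed positively curved metrics on all homotopy seven-spheres. Their method extends to the \emph{star spheres} of Dur\'an--P\"uttmann--Rigas~\cite{DPR} and Speran\c{c}a~\cite{Sp}, as shown by Deng, Hu and Zhang~\cite{DHZ} and by Galaz-Garc\'ia~\cite{GG1}. These are the twisted spheres with attaching map
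\begin{equation}\label{eq:star}
 \sigma_\beta:S(V)\longrightarrow S(V),\qquad \sigma_\beta(x)=\beta(x)^{-1}x,
\end{equation}
where \(V\) is an orthogonal representation of \(S^3\) and \(\beta:S(V)\to S^3\) is \emph{equivariant}, meaning that \(\beta(qx)=q\beta(x)q^{-1}\). Positively curved exotic spheres are now known in infinitely many odd and even dimensions~\cite{GG2,Even}. In dimensions \(8\), \(9\), \(10\) and \(13\), every homotopy sphere with \(\alpha=0\) is positively curved~\cite{GG1,CDNZ,CDN,LLY}.

Such two-disk constructions change the smooth structure near a single point. A projective space has further smooth structures, which differ from the standard one along a linear subspace of positive dimension. The space \(\CP^6\) is a test case. The group \(\Theta_{12}\) of homotopy twelve-spheres is trivial~\cite{KM}, so none of its exotic structures is a connected sum with a homotopy sphere. To reach them, one has to twist a whole bundle of spheres. We prove a general theorem of this kind.

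\subsection{Main results}

\begin{theorem}\label{thm:main}
Every smooth manifold homeomorphic to \(\CP^6\) admits a Riemannian metric of strictly positive sectional curvature; these manifolds form four diffeomorphism classes. There is also a positively curved manifold which is homeomorphic to \(\CP^7\) but is not diffeomorphic to \(\CP^7\#\Sigma\) for any homotopy sphere \(\Sigma\).
\end{theorem}

The main geometric result holds in all dimensions. Let \(A\) and \(W\) be orthogonal representations of a compact Lie group \(\Gamma\), possibly trivial, with \(\dim A\ge1\) and \(\dim W\ge3\). A \emph{positive family} over \(A\) consists of
\begin{itemize}
\item a smooth \(\Gamma\)-equivariant fibre bundle \(\pi:E\to A\);
\item a smooth \(\Gamma\)-invariant metric on its vertical tangent bundle, with positive sectional curvature on each fibre;
\item an equivariant trivialization of \(E\) over \(\{|z|>\frac12\}\), which maps each fibre isometrically to the unit sphere \(S(W)\).
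\end{itemize}
The trivialization defines the \emph{closure} of the family, the closed \(\Gamma\)-manifold
\[
 \widehat E=\pi^{-1}(D(A))\cup_{S(A)\times S(W)}\bigl(S(A)\times D(W)\bigr).
\]

\begin{theorem}[Positive families]\label{thm:families}
The closure of every positive family admits a \(\Gamma\)-invariant metric of strictly positive sectional curvature.
\end{theorem}

The fibre metrics need not have any symmetry. For comparison, a sphere bundle with strictly \(1/4\)-pinched fibres is linear~\cite{FGKO}.

Theorem~\ref{thm:families} also gives structure to the set of positively curved homotopy spheres. Write \(g_0\) for the unit round metric and \(\cR^+(S^k)\) for the space of positively curved metrics on \(S^k\). Call a diffeomorphism \(\sigma\) of \(S^k\) \emph{positive} if \(\sigma^*g_0\) and \(g_0\) lie in the same path component of \(\cR^+(S^k)\). Let \(\Theta_n^+\subset\Theta_n\) consist of the twisted spheres \(D^n\cup_\sigma D^n\) with \(\sigma\) positive and orientation preserving. A compactly supported family \(\phi:\Rr^p\to\Diff_c(\Rr^k)\subset\Diff(S^k)\) defines the compactly supported diffeomorphism \((z,y)\mapsto(z,\phi_z(y))\) of \(\Rr^{p+k}\). The resulting twisted sphere is the \emph{Gromoll sphere} of \(\phi\)~\cite{Gr}.

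\begin{theorem}\label{thm:spheres}
For \(n\ge7\), the set \(\Theta_n^+\) is a subgroup of \(\Theta_n\), and its elements admit positive sectional curvature. It contains
\begin{enumerate}
\item[(i)] every star sphere whose representation \(V\) has a nonzero fixed vector;
\item[(ii)] the Gromoll sphere of every \(\phi\), with \(k\ge2\) and \(p+k+1=n\), for which \(z\mapsto\phi_z^*g_0\) is trivial in \(\pi_p\cR^+(S^k)\).
\end{enumerate}
For every \(p\ge1\), the Milnor--Munkres--Novikov pairing maps \(\pi_p\mathrm{SO}(n-1)\times\Theta_n^+\) into \(\Theta_{n+p}^+\).
\end{theorem}

The closest earlier result is due to Chen, Deng, Ni and Zhang~\cite{CDNZ}, who treated a Hopf twist in dimension nine by constructing a positively curved cylinder.

\begin{remark}
These results fall short of answering the opening question. In particular, we do not decide whether every homotopy sphere with \(\alpha=0\), or even every one bounding a parallelizable manifold, admits positive sectional curvature.
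\end{remark}

\subsection{The construction}
Section~\ref{sec:models} shows that every smoothing of \(\CP^6\) is obtained by cutting along the normal \(S^7\)-bundle of a linear \(\CP^2\) and regluing by a family of maps of the form \eqref{eq:star}. The families are built from Speran\c{c}a's exotic spheres of dimensions eight and ten. The obstructions to their existence are multiples of Whitehead products in a topological group, and therefore vanish.

Section~\ref{sec:families} proves Theorem~\ref{thm:families}. A thin ellipsoid is fibred by round spheres over the interior of a Euclidean ball. As its thickness tends to zero, the fibre metric can be varied without loss of positivity, provided that the variation is slow in the \emph{hyperbolic} metric of the ball. That metric is complete, and any given family can be spread out until it is slow enough. Over a one-dimensional base, the idea of slow variation is familiar from Gromov--Lawson~\cite{GL} and from Perelman's neck~\cite{Pe}, for scalar and Ricci curvature respectively.

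Section~\ref{sec:isotopy} supplies the fibre metrics. We use the two curvature estimates of He--Liu--Yau on a single closed sphere. They yield a path of positively curved metrics from \(g_0\) to \(\sigma_\beta^*g_0\), uniformly in compact families. Section~\ref{sec:proofs} assembles these pieces.

\subsection{Conventions and notation}
The unit sphere and disk of a Euclidean space or vector bundle are denoted by \(S(\cdot)\) and \(D(\cdot)\). We put \(\cK(X,Y)=\langle R(X,Y)Y,X\rangle\), with the sign that makes the round sphere positively curved. An algebraic curvature tensor is \emph{positive} if \(\cK(X,Y)>0\) for all independent \(X,Y\). The group \(S^3\) consists of the unit quaternions, and \(Q\) is the Euclidean inner product on its Lie algebra. We write \(a_+=\max\{a,0\}\).

A fibrewise diffeomorphism \(\Phi\) of a sphere bundle \(S(\nu)\) is \emph{positive} if there is a smooth path of vertical metrics \(\gamma_t\), positively curved on every fibre, from the round metric \(\gamma_0\) to \(\gamma_1=\Phi^*\gamma_0\). Pulling back and concatenating paths shows that the positive fibrewise diffeomorphisms form a group which is closed under fibrewise isotopy.

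\section{The twisted projective models}\label{sec:models}

Fix \(0\le a\le3\), and let \(S^1\) act by scalars on \(A=\Cc^{a+1}\) and \(W=\Cc^4\). The normal bundle of \(\CP^a=P(A)\) in \(\CP^{a+4}=P(A\oplus W)\) is \(\nu_a=S(A)\times_{S^1}W\), of real rank eight. For a fibrewise diffeomorphism \(\Phi\) of \(S(\nu_a)\), put
\begin{equation}\label{eq:model}
 M(\Phi)=\bigl(D(A)\times_{S^1}S(W)\bigr)\cup_\Phi D(\nu_a).
\end{equation}
Coning off \(\Phi^{-1}\) in each fibre gives a homeomorphism \(M(\Phi)\to M(\mathrm{id})=\CP^{a+4}\).

If \(S^3\) acts orthogonally on the fibres of a Euclidean vector bundle \(\cU\), then a smooth equivariant map \(\beta:S(\Rr\oplus\cU)\to S^3\) defines a fibrewise map \(\sigma_\beta\) by \eqref{eq:star}. Equivariance gives \(\sigma_\beta\sigma_{\beta'}=\sigma_{\beta\beta'}\), so \(\sigma_\beta\) is a diffeomorphism.

\begin{proposition}[The models]\label{prop:models}
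There are a Euclidean vector bundle \(\cU\to\CP^3\) with a fibrewise orthogonal \(S^3\)-action and an isometry \(\nu_3\cong\Rr\oplus\cU\) with the following properties.
\begin{enumerate}
\item[(a)] Every smooth manifold homeomorphic to \(\CP^6\) is diffeomorphic to \(M(\sigma_\beta)\) for an equivariant map \(\beta\) over \(\CP^2\). There are four diffeomorphism classes.
\item[(b)] For some equivariant map \(\beta\) over \(\CP^3\), the manifold \(M(\sigma_\beta)\) is not diffeomorphic to \(\CP^7\#\Sigma\) for any \(\Sigma\in\Theta_{14}\).
\end{enumerate}
\end{proposition}

Smooth structures on these spaces have been studied by Brumfiel~\cite{Br} and Kasilingam~\cite{Ka}. We need the particular form of the models, and include the count for completeness.

\subsection{Two equivariant maps}
Let \(U=\Hh\oplus\operatorname{Im}\Hh\), with the action \(q(x,y)=(qx,qyq^{-1})\). A \emph{star bundle} over a linear \(S^3\)-sphere is a principal right \(S^3\)-bundle with a commuting free left action \(\star\) which covers the linear action. The basic example is the Gromoll--Meyer bundle \(\mathrm{Sp}(2)\to S^7\).

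Speran\c{c}a~\cite[Theorem~1]{Sp} pulls this bundle back by equivariant maps
\[
 f_8:S(\Rr^2\oplus U)\longrightarrow S^7,\qquad
 f_{10}:S(\Rr^4\oplus U)\longrightarrow S^7.
\]
He proves that the quotients by \(\star\) are the exotic eight-sphere \(\Sigma^8\) and an element \(\Sigma^{10}\) of order three in \(\Theta_{10}\). The map \(f_8\) is a suspension of the Hopf map, and depends on \(x\in\Hh\) only through \(xi\bar x\). Hence the circle action \(x\mapsto xe^{it}\) lifts to the first bundle. The lift commutes with both \(S^3\)-actions and is trivial over \(\{x=0\}\).

We put both bundles in polar form, as in~\cite{GG1}. Take two antipodal fixed points as poles. Injective endomorphisms of \(S^3\) are inner, so each polar fibre contains a point \(p\) with \(q\star p=pq\) for all \(q\). Transport these points along meridians, using a connection which is invariant under \(\star\) and, in the first case, under the circle. In the two resulting trivializations the action is \(q\star(\zeta,u)=(q\zeta,qu)\). The transition function \(\beta\) is equivariant and constant along meridians. The quotient coordinates \(u^{-1}\zeta\) then exhibit the quotient as the twisted sphere of \(\sigma_\beta\). We obtain
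\[
 \beta_8:S(\Rr\oplus U)\longrightarrow S^3,\qquad
 \beta_{10}:S(\Rr\oplus\Rr^2\oplus U)\longrightarrow S^3,
\]
with twisted spheres \(\Sigma^8\) and \(\pm\Sigma^{10}\), and \(\beta_8\) is invariant under the circle.

Regard the two domains as the one-point compactifications of \(U\) and \(\Rr^2\oplus U\). An equivariant map takes the value \(\pm1\) at infinity. Changing its sign composes \(\sigma_\beta\) with a rotation, so we may assume that this value is \(1\).

Let \(\cG\) be the topological group of continuous equivariant maps \(S(\Rr\oplus U)\to S^3\) with value \(1\) at infinity. Then \(\beta_8\in\cG\), and the adjoint of \(\beta_{10}\) is a class \(b\in\pi_2(\cG,1)\). A second copy \(Z\) of the unit quaternions acts on \(U\) by right multiplication of \(x\). It commutes with \(S^3\), and therefore acts on \(\cG\) by automorphisms, \((u\cdot\beta)(x,y)=\beta(xu,y)\).

\subsection{Two families}
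Identify \(\Cc^4\) with \(\Hh^2\). Then \(\nu_3\) is the pullback, under the twistor map \(\CP^3\to S^4\), of the sum of two copies of the quaternionic Hopf bundle. The clutching class of this sum is twice a generator of \(\pi_3\mathrm{SO}(8)\cong\Zz\). The action of \(Z\) on \(\Rr\oplus U\) also represents a generator. The sum is therefore isometric to \(\Rr\oplus\cU\), where \(\cU\to S^4\) has fibre \(U\) and a clutching map \(S^3\to Z\) of degree \(\pm2\). We also write \(\cU\) for its pullback to \(\CP^3\).

Sections of the associated bundle with fibre \(\cG\) are equivariant maps \(S(\Rr\oplus\cU)\to S^3\). Such maps, and homotopies between them, can be made smooth by equivariant approximation. The principal \(Z\)-bundle is trivial over \(\CP^1\), and we fix a trivialization there.

\begin{lemma}\label{lem:sections}
There is a section \(\beta'\) over \(\CP^3\) with value \(\beta_8\) at a point. There is a section \(\beta''\) over \(\CP^2\) whose restriction to \(\CP^1\) represents \(2b\in\pi_2(\cG,1)\).
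\end{lemma}

\begin{proof}
Let \(\eta:S^3\to S^2\) be the Hopf map. Up to sign, \(2\eta\) is the Whitehead square of the identity of \(S^2\). Whitehead products vanish in every component of a topological group. Hence
\begin{equation}\label{eq:whitehead}
 2[m\circ\eta]=0\qquad\text{for every map }m:S^2\to\cG.
\end{equation}

Since \(\beta_8\) is invariant under the circle, the orbit map \(u\mapsto u\cdot\beta_8\) factors through \(Z\to Z/S^1=S^2\). By \eqref{eq:whitehead}, its composite with a map of degree \(\pm2\) is null-homotopic. Thus the constant section \(\beta_8\) over one hemisphere of \(S^4\) extends over the other. Its pullback is \(\beta'\).

Write \(\CP^2=\CP^1\cup_\eta D^4\), and let \(c:S^3\to Z\) be the based transition map over the boundary of the cell. A based section \(m:\CP^1\to\cG\) extends if \(u\mapsto c(u)\cdot m(\eta(u))\) is null-homotopic. The action map \(Z\times\cG\to\cG\) is constant on \(Z\times\{1\}\), so this class in \(\pi_3(\cG,1)\) equals \([m\circ\eta]\). A self-map of \(S^2\) of degree two multiplies \(\eta\) by four. For \([m]=2b\) the obstruction is therefore \(4[b\circ\eta]\), which vanishes by \eqref{eq:whitehead}.
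\end{proof}

Put \(\Phi'=\sigma_{\beta'}\) and \(\Phi''=\sigma_{\beta''}\).

\subsection{The smoothing classes}
Let \(\cC_n=[\CP^n,\Top/O]\). For \(n\ge3\), this abelian group classifies the smoothings of \(\CP^n\) up to concordance, and concordant smoothings are isotopic. The classification has a relative form. It is natural under restriction to open sets and under pullback to total spaces of vector bundles~\cite{KS,HM}. The groups \(\pi_{2n}(\Top/O)\) vanish for \(n\le3\) and equal \(\Theta_{2n}\) for \(n\ge3\). We have
\[
 \Theta_8=\Zz/2,\qquad\Theta_{10}=\Zz/6,\qquad\Theta_{12}=0,
\]
and \(\alpha:\Theta_{10}\to\Zz/2\) is onto~\cite{KM,Hit}. In the exact sequences
\begin{equation}\label{eq:exact}
 \Theta_{2n}\xrightarrow{\ \iota\ }\cC_n\longrightarrow\cC_{n-1},
\end{equation}
adding \(\iota(\Sigma)\) corresponds to taking the connected sum with \(\Sigma\). In particular, \(\cC_3=0\), the group \(\cC_4\) is generated by \(\iota(\Sigma^8)\), and \(\cC_6\to\cC_5\) is injective.

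Let \(s(\Phi)\in\cC_{a+4}\) be the class of \(M(\Phi)\). It is pulled back from the Thom space of \(\nu_a\), where it classifies a smoothing of \(D(\nu_a)\) relative to the boundary. Over a tubular neighborhood of \(\CP^{a-1}\) in \(\CP^a\), the map \(\Phi\) is fibrewise isotopic to the pullback of its restriction to \(\CP^{a-1}\). Naturality therefore gives
\[
 s(\Phi)|_{\CP^{a+3}}=s(\Phi|_{\CP^{a-1}}).
\]
Consequently, for integers \(i\) and \(l\), with a fixed sign,
\begin{equation}\label{eq:classes}
\begin{aligned}
 s\bigl((\Phi')^i\bigr)\big|_{\CP^4}&=i\,\iota(\Sigma^8),\\
 s\bigl((\Phi')^i(\Phi'')^l\bigr)\big|_{\CP^5}
 &=s\bigl((\Phi')^i\bigr)\big|_{\CP^5}\pm2l\,\iota(\Sigma^{10}).
\end{aligned}
\end{equation}
The first formula is the case \(a=0\) of the construction. For the second, isotope \(\Phi''|_{\CP^1}\) to have compact support in \(O\times U\cong\Rr^9\), where \(O\subset\CP^1\) is an open disk. There it consists of two disjoint copies of \(\sigma_{\beta_{10}}\). The two smoothings agree outside the ten-cell \(\overline O\times D^8\), and differ by regluing that cell with \(2l\) such copies.

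\begin{lemma}\label{lem:alpha}
If \(s\in\cC_6\) and \(s|_{\CP^5}=\iota(\Sigma)\), then \(\alpha(\Sigma)=0\).
\end{lemma}

\begin{proof}
Zhang's congruence~\cite{Zh} states that if \(M\) is a closed spin\({}^c\) manifold of dimension \(8k+4\) with determinant class \(x\), and \(N\subset M\) is a submanifold dual to \(x\) with the induced spin structure, then
\[
 \alpha(N)\equiv\langle\widehat A(M)e^{x/2},[M]\rangle\pmod 2.
\]
Let \(M\) be the smoothing \(s\), and let \(x\) be the hyperplane class. By naturality, the smoothing of a tubular neighborhood of \(\CP^5\) is that of a line bundle over \(\CP^5\#\Sigma\). We may therefore take \(N=\CP^5\#\Sigma\). Rational Pontryagin classes are topological invariants, so the right side is the same as for the standard \(\CP^6\). Hence \(\alpha(\CP^5\#\Sigma)=\alpha(\CP^5)\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:models}]
Let \(s\in\cC_6\). For some \(i\in\{0,1\}\), the class \(s-s((\Phi')^i)\) vanishes on \(\CP^4\). By \eqref{eq:exact} and Lemma~\ref{lem:alpha}, its restriction to \(\CP^5\) is a multiple of \(\iota(\Sigma^{10})\). Formula \eqref{eq:classes} and the injectivity of \(\cC_6\to\cC_5\) give
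\[
 s=s\bigl((\Phi')^i(\Phi'')^l\bigr)\qquad\text{for some }l\in\{0,1,2\}.
\]
This proves the first assertion of (a), and shows that \(|\cC_6|\le6\).

To distinguish the manifolds, pass to normal invariants in \([\CP^n,G/O]\). The maps \(\Theta_{2n}\to\pi_{2n}(G/O)\) are injective for \(n=4,5\). Also, \(\pi_j(G/O)=0\) for \(j=3,5,7\), and \(\pi_9(G/O)\) is a \(2\)-group~\cite{KM,MM}. The cofibration sequences show that \(\pi_8(G/O)\to[\CP^4,G/O]\) is injective, and that the kernel of \(\pi_{10}(G/O)\to[\CP^5,G/O]\) is a \(2\)-group. Thus the normal invariant of \(s(\Phi')\) has order two on \(\CP^4\), and that of \(s(\Phi'')\) has order three on \(\CP^5\). It follows that \(\cC_6\cong\Zz/6\), and that this group injects into \([\CP^6,G/O]\).

Every self-homotopy equivalence of \(\CP^n\) is homotopic to the identity or to complex conjugation. Smoothings with diffeomorphic underlying manifolds therefore have equal or conjugate normal invariants. In particular, the elements of orders \(1,2,3,6\) in \(\cC_6\) give four different manifolds. Conjugation has degree \(-1\) on \(\CP^5\), so it inverts the \(3\)-torsion of \(\cC_6\), and there are no further diffeomorphism classes.

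Finally, the normal invariant of \(\CP^7\#\Sigma\) vanishes on \(\CP^4\), whereas that of \(M(\Phi')\) does not. This proves (b).
\end{proof}

\section{Positive families over a ball}\label{sec:families}

Let \(\pi:E\to A\) be a positive family. Call a symmetric two-tensor \(\gamma\) on \(E\) \emph{admissible} if it restricts to a positively curved metric on every fibre and, in the given trivialization, equals the pullback of \(g_0\) over \(\{|z|\ge1\}\).

Let \(B\subset A\) be the open unit ball. For \(L>0\), put
\[
 f(x)=\sqrt{1-|x|^2},\qquad
 \vartheta_L(x)=L^{-1}\bigl(1-2\log f(x)\bigr)x.
\]
The map \(\vartheta_L:B\to A\) is an \(O(A)\)-equivariant diffeomorphism. Let \(E_L\to B\) and \(\gamma_L\) be the pullbacks of \(E\) and \(\gamma\), and consider
\begin{equation}\label{eq:metric}
 g_{L,\eps}=|dx|^2+\eps^2h_L,\qquad h_L=df^2+f^2\gamma_L.
\end{equation}
Over \(\{|\vartheta_L|\ge1\}\), the map \((x,y)\mapsto(x,\eps f(x)y)\) is an isometric embedding into the ellipsoid
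\[
 \{(x,w)\in A\oplus W:\ |x|^2+\eps^{-2}|w|^2=1\}.
\]
Its image, together with \(S(A)\times\{0\}\), is a copy of \(S(A)\times D(W)\). Thus \(g_{L,\eps}\) extends to a smooth tensor on \(\widehat E\). It is a positively curved metric except possibly over the compact set \(K_L=\{|\vartheta_L|\le1\}\subset B\).

\begin{proposition}[Thin metrics]\label{prop:thin}
Let \(\gamma\) be admissible. For all sufficiently large \(L\), and then for all sufficiently small \(\eps>0\), the tensor \(g_{L,\eps}\) is a positively curved metric on \(\widehat E\). For a smooth path \(\gamma^t\), \(t\in[0,1]\), of admissible tensors, \(L\) and \(\eps\) can be chosen independently of \(t\).
\end{proposition}

We first compute the limit of the curvature as \(\eps\to0\). We then evaluate it for a constant family and choose \(L\).

\subsection{The limiting curvature}
Consider a fibre bundle over an open subset of a Euclidean space, and a symmetric two-tensor \(h\) on its total space which is positive definite on the fibres. Use bundle coordinates \((x^i,y^a)\), where the \(x^i\) are arbitrary \emph{affine} coordinates on the base. Capital indices run over all coordinates, and commas denote partial derivatives. Put
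\[
 \Gamma_{IJK}=\tfrac12(h_{JK,I}+h_{IK,J}-h_{IJ,K}),
\]
and let \((h^{ab})\) be the inverse of the vertical block \((h_{ab})\).

\begin{lemma}\label{lem:limit}
On each compact set, \(g_\eps=|dx|^2+\eps^2h\) is a Riemannian metric for small \(\eps\). The covariant curvature tensor of \(g_\eps\), divided by \(\eps^2\), converges uniformly to the tensor
\begin{equation}\label{eq:limit}
\begin{aligned}
 R^0(h)_{IJKM}={}&\tfrac12\bigl(h_{JM,IK}-h_{JK,IM}-h_{IM,JK}+h_{IK,JM}\bigr)\\
 &+h^{ab}\bigl(\Gamma_{IKa}\Gamma_{JMb}-\Gamma_{JKa}\Gamma_{IMb}\bigr).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The vertical block of \(g_\eps\) is \(\eps^2(h_{ab})\), and its Schur complement is \(|dx|^2+O(\eps^2)\). Hence \(g_\eps\) is positive definite for small \(\eps\), and
\[
 g_\eps^{ij}=O(1),\qquad g_\eps^{ia}=O(1),\qquad
 g_\eps^{ab}=\eps^{-2}h^{ab}+O(1).
\]
The coefficients of \(|dx|^2\) are constant, so the Christoffel symbols of the first kind of \(g_\eps\) are \(\eps^2\Gamma_{IJK}\). By the coordinate formula for curvature, \(g_\eps(R(\partial_I,\partial_J)\partial_K,\partial_M)\) is \(\eps^2\) times the first line of \eqref{eq:limit}, plus
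\[
 \eps^4g_\eps^{PN}\bigl(\Gamma_{IKP}\Gamma_{JMN}-\Gamma_{JKP}\Gamma_{IMN}\bigr).
\]
After division by \(\eps^2\), only the vertical values of \(P\) and \(N\) survive in the limit.
\end{proof}

We use three properties of \eqref{eq:limit}. It depends continuously on the two-jet of \(h\). It satisfies \(R^0(\lambda h)=\lambda R^0(h)\) for constants \(\lambda>0\). Finally, it involves only the affine structure of the base, and not its Euclidean metric.

\subsection{A constant family}

\begin{lemma}\label{lem:constant}
Let \((S,\gamma)\) be a closed positively curved manifold. Let \(u\) be a smooth function near \(0\in\Rr^j\) with \(u(0)=1\) and \(\Hess u(0)=-\operatorname{Id}\). Then \(R^0(du^2+u^2\gamma)\) is positive along \(\{0\}\times S\).
\end{lemma}

\begin{proof}
The metric \(|d\xi|^2+\eps^2du^2+\eps^2u^2\gamma\) is a warped product. Its base metric \(g_B\) is that of the graph of \(r=\eps u\), and its warping function is \(r\). For base vectors \(X,Y\) and fibre vectors \(P,N\), with fibre norms taken in \(\gamma\), the warped product formula reads
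\begin{align*}
 \cK(X+P,Y+N)={}&\cK_B(X,Y)+r^2\bigl(\cK_\gamma(P,N)-|dr|_B^2\,|P\wedge N|^2\bigr)\\
 &-r\bigl(H(X,X)|N|^2-2H(X,Y)\langle P,N\rangle+H(Y,Y)|P|^2\bigr),
\end{align*}
where \(H=\Hess_Br\). At \(\xi=0\) we have \(H=-\eps\operatorname{Id}+O(\eps^3)\), and the Gauss equation gives \(\cK_B(X,Y)=\eps^2|X\wedge Y|^2+O(\eps^4)\). The limit of \(\eps^{-2}\cK\) is therefore
\[
 |X\wedge Y|^2+|X\otimes N-Y\otimes P|^2+\cK_\gamma(P,N).
\]
The three terms control the three components of \((X+P)\wedge(Y+N)\). Their sum is positive unless this bivector vanishes.
\end{proof}

\subsection{Choice of the scales}
Fix \(x_0\in B\), and put \(\tau=|x_0|\) and \(\rho=f(x_0)\). In orthonormal coordinates with \(x_0=\tau e_1\), define
\[
 T(\xi_1,\xi')=(\rho^2\xi_1,\rho\,\xi').
\]
In the affine chart \(x=x_0+T\xi\), we have \(f=\rho\,u_\tau\), where
\begin{equation}\label{eq:normalized}
 u_\tau(\xi)^2=1-2\tau\xi_1-(1-\tau^2)\xi_1^2-|\xi'|^2.
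\end{equation}
These functions are positive and jointly smooth for \(|\xi|\le\frac14\) and \(\tau\) in the \emph{closed} interval \([0,1]\). Expanding the square root gives
\[
 u_\tau(\xi)=1-\tau\xi_1-\tfrac12|\xi|^2+O(|\xi|^3),
\]
so each \(u_\tau\) satisfies the hypothesis of Lemma~\ref{lem:constant}. In the same chart,
\begin{equation}\label{eq:slow}
 \vartheta_L(x_0+T\xi)-\vartheta_L(x_0)
 =\frac1L\Bigl((1-2\log\rho)\,T\xi-2\log u_\tau(\xi)\,(x_0+T\xi)\Bigr).
\end{equation}
Since \(\|T\|\le\rho\) and \(\rho(1-2\log\rho)\le2\), the right side is \(O(L^{-1})\) in every \(C^m\)-norm on \(\{|\xi|\le\frac14\}\), uniformly in \(x_0\in B\).

\begin{remark}
The tensor \(-f^{-1}\Hess f\) is the Klein hyperbolic metric on \(B\), and \(T\) is an orthonormal frame for it. Estimate \eqref{eq:slow} says that \(\vartheta_L\) varies slowly in this metric.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
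We treat a path \(\gamma^t\), and write \(h_L^t\) for the corresponding tensors. We claim that, for large \(L\), the tensor \(R^0(h_L^t)\) is positive over \(K_L\) for all \(t\).

Otherwise there are \(L_m\to\infty\), \(t_m\in[0,1]\) and \(x_m\in K_{L_m}\) such that positivity fails somewhere over \(x_m\). After passing to a subsequence,
\[
 t_m\to t,\qquad |x_m|\to\tau\in[0,1],\qquad \vartheta_{L_m}(x_m)\to z\in D(A).
\]
Trivialize \(E\) near \(z\), with fibre \(S=\pi^{-1}(z)\), and use the affine chart \(\xi\) centered at \(x_m\). By \eqref{eq:slow}, the maps \(\vartheta_{L_m}\) converge smoothly in these charts to the constant map \(z\). The pullbacks of \(\gamma^{t_m}\) thus converge smoothly on \(\{|\xi|\le\frac14\}\times S\) to the pullback of \(\gamma^t|_S\) from the second factor. By \eqref{eq:normalized},
\[
 f(x_m)^{-2}h^{t_m}_{L_m}\longrightarrow du_\tau^2+u_\tau^2\,\gamma^t|_S
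 \qquad\text{in }C^2.
\]
By Lemma~\ref{lem:constant}, the tensor \(R^0\) of the limit is positive along the compact set \(\{0\}\times S\). Homogeneity, affine invariance and continuity of \(R^0\) imply the same for \(h^{t_m}_{L_m}\) when \(m\) is large. This contradiction proves the claim.

Fix such an \(L\). The part of \(E_L\) over \(K_L\) is compact, and the convergence in Lemma~\ref{lem:limit} is uniform in \(t\). For small \(\eps\), the tensors \eqref{eq:metric} are therefore positively curved metrics there. On the remainder of \(\widehat E\) they are the metric of the ellipsoid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
Choose a \(\Gamma\)-invariant horizontal distribution on \(E\) which is the product distribution over \(\{|z|\ge1\}\). Extend the vertical metric by zero on this distribution. The resulting tensor is admissible and invariant, so the metric given by Proposition~\ref{prop:thin} is invariant as well.
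\end{proof}

\section{The fibrewise isotopy}\label{sec:isotopy}

\begin{theorem}[Positive isotopy]\label{thm:isotopy}
Let \(\cU\) be a Euclidean vector bundle of rank at least two over a closed manifold, with a fibrewise orthogonal \(S^3\)-action. For every smooth equivariant map \(\beta:S(\Rr\oplus\cU)\to S^3\), the fibrewise diffeomorphism \(\sigma_\beta\) is positive.
\end{theorem}

We describe the construction on one fibre \(S\). It uses only the Euclidean structure, the action, the map \(\beta\), and constants which are chosen uniformly over the compact base. It therefore gives smooth vertical metrics on the whole bundle.

Write the points of \(S\) as \((\cos\theta,\sin\theta\,v)\), with \(0\le\theta\le\pi\) and \(|v|=1\). Precompose \(\beta\) with a smooth homotopy which changes only \(\theta\) and finally maps \(\{\theta\ge\pi/4\}\) to the pole \(\theta=\pi\). This changes \(\sigma_\beta\) by an isotopy. The value of \(\beta\) at that pole is \(\pm1\), and \(-1\) acts isometrically. We may thus assume that
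\[
 \beta=1\qquad\text{on }\{\theta\ge\pi/4\}.
\]

\subsection{The quotient metrics}
Let \(g_B\) be a rotationally symmetric metric on \(S\), and let \(r>0\) be a smooth function on \(S\) depending only on \(\theta\). For \(t\in[0,1]\), equip \(S\times S^3\) with the metric
\begin{equation}\label{eq:connection}
 g_B+r^2Q(\omega_t,\omega_t),\qquad
 \omega_t=t\,u^{-1}(\beta^{-1}d\beta)u+u^{-1}du.
\end{equation}
The free action \(q\star(x,u)=(qx,qu)\) is isometric, and \((x,u)\mapsto u^{-1}x\) identifies its quotient with \(S\). Denote the quotient metric by \(g(r,t)\). By O'Neill's formula~\cite{ON}, it is positively curved wherever \eqref{eq:connection} is positive on the planes orthogonal to the \(\star\)-orbits.

The map \((x,u)\mapsto(x,\beta(x)u)\) commutes with \(\star\), pulls \(\omega_0\) back to \(\omega_1\), and induces \(\sigma_\beta\) on the quotient. Hence
\begin{equation}\label{eq:gauge}
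 g(r,1)=\sigma_\beta^*\,g(r,0).
\end{equation}

We use the following result of He--Liu--Yau~\cite[Proposition~3.1]{HLY}. The stated dependence of \(\eps_0\) is explicit in its proof.

\begin{lemma}\label{lem:HLY}
Let \(\omega\) be a connection on a principal \(S^3\)-bundle over a compact manifold, possibly with boundary, whose metric \(g_B\) has sectional curvature at least one. Suppose that its curvature satisfies \(|\Omega|\le M_0\) and \(|D\Omega|\le M_1\), and that
\[
 \Hess\varphi\ge\bigl(64M_0^2+1024(M_1+1)^2+4\bigr)g_B.
\]
Then \(g_B+\eps e^{-\eps\varphi}Q(\omega,\omega)\) has positive sectional curvature for \(0<\eps<\eps_0\), where \(\eps_0\) depends only on \(M_0\), \(M_1\) and the \(C^1\)-norm of \(\varphi\).
\end{lemma}

On the round cap \(\{\theta\le\pi/3\}\), the function \(\varphi=K(1-\cos\theta)\) satisfies \(\Hess\varphi\ge\frac K2g_0\). Fix \(K\) so large that Lemma~\ref{lem:HLY} applies on this cap to every \(\omega_t\) in every fibre.

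\subsection{The flat connection}
We next recall the horizontal estimate of~\cite[Section~5.1]{HLY}, allowing both signs for the derivatives. Write the base metric as \(ds^2+F(s)^2g_0\), and let primes denote derivatives in \(s\). Choose \(C\) with \(|\zeta\cdot v|\le C|\zeta||v|\) for the infinitesimal action of \(\zeta\in\operatorname{Im}\Hh\).

For \(t=0\), the metric \eqref{eq:connection} is doubly warped. In orthonormal components, a vector orthogonal to the \(\star\)-orbit has the form \(\lambda\partial_s+X+JX\). Here \(X\) is angular, \(JX\) is tangent to \(S^3\), and \(J\) is linear with \(\|J\|\le CF/r\). For a second such vector \(\mu\partial_s+Y+JY\), put \(Z=\lambda Y-\mu X\). Then
\begin{align*}
 \cK={}&-\frac{F''}F|Z|^2-\frac{r''}r|JZ|^2
 +\frac{1-F'^2}{F^2}|X\wedge Y|^2\\
 &+\frac{1-r'^2}{r^2}|JX\wedge JY|^2
 -\frac{F'r'}{Fr}|X\otimes JY-Y\otimes JX|^2.
\end{align*}
By making \(X\) and \(Y\) orthogonal, one sees that the last squared norm is at most \(2\|J\|^2|X\wedge Y|^2\). If \(|r'|\le1\), it follows that
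\[
 \cK\ge P_1|Z|^2+P_2|X\wedge Y|^2,
\]
where
\begin{equation}\label{eq:coefficients}
 P_1=-\frac{F''}F-C^2F^2\Bigl(\frac{r''}{r^3}\Bigr)_+,\qquad
 P_2=\frac{1-F'^2}{F^2}-2C^2F\Bigl(\frac{F'r'}{r^3}\Bigr)_+.
\end{equation}
The sum \(|Z|^2+|X\wedge Y|^2\) is the squared area of the projection to \(S\), and \(J\) is bounded. Thus \(g(r,0)\) is positively curved if \(P_1\) and \(P_2\) have positive lower bounds. The conclusion extends to the poles by continuity.

\subsection{Choice of the profiles}
Put \(c=\cos\theta\). Let \(\chi(c)\) be smooth and nonincreasing, equal to \(1\) for \(c\le0\) and to \(0\) for \(c\ge\frac12\). For \(\Lambda\ge0\), take the smooth metric
\[
 g_B=g_0+\Lambda\chi(c)\,dc^2
\]
on \(S\). It is round on the cap. We have \(F=\sin\theta\) and \(ds=N\,d\theta\), where \(N^2=1+\Lambda\chi F^2\). Therefore
\begin{equation}\label{eq:base}
 F'=\frac cN,\qquad
 -\frac{F''}F=\frac1N\frac d{dc}\Bigl(\frac cN\Bigr),\qquad
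 \frac{1-F'^2}{F^2}=\frac{1+\Lambda\chi}{N^2}.
\end{equation}
For \(c\ge0\), the function \(N\) is nonincreasing in \(c\), so \(-F''/F\ge N^{-2}\). For \(c\le0\), we have \(-F''/F=(1+\Lambda)N^{-4}\). Hence \(g_B\) is positively curved for every \(\Lambda\ge0\).

Fix \(\Lambda>1\) so large that
\begin{equation}\label{eq:Lambda}
 \sqrt{1+\Lambda}>C^2K,\qquad \frac{1+\Lambda}4>\frac{C^2K}{\sqrt\Lambda}.
\end{equation}
Choose a smooth function \(\psi:[0,\infty)\to[0,1]\) with \(\psi(x)=x\) near zero, \(\psi=1\) on \([1,\infty)\), and \(0\le d\psi/dx\le2\). Define \(w:[0,\pi]\to[0,1]\) as follows. On \([0,\pi/2]\) it is smooth and nondecreasing, equal to \(\sin\theta\) on \([0,\pi/3]\) and to \(1\) near \(\pi/2\). On \([\pi/2,\pi]\) it is \(\psi(\sqrt\Lambda\,F)\). Extend \(\varphi\) from the cap by
\[
 \varphi'=Kw.
\]
Near \(\theta=\pi\) we have \(d\varphi=-K\sqrt\Lambda\,N\,dc\), so \(\varphi\) is smooth on \(S\).

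For \(\tau\in[0,1]\), put \(r_\tau^2=\eps e^{-\tau\eps\varphi}\). As \(\eps\to0\), uniformly in \(\tau\) and \(\theta\),
\[
 r_\tau'\to0,\qquad
 \frac{r_\tau'}{r_\tau^3}\to-\frac\tau2\varphi',\qquad
 \frac{r_\tau''}{r_\tau^3}\to-\frac\tau2\varphi''.
\]
The limits of the coefficients \eqref{eq:coefficients} are consequently at least
\begin{equation}\label{eq:limits}
 -\frac{F''}F-\frac{C^2}2F^2(-\varphi'')_+
 \qquad\text{and}\qquad
 \frac{1-F'^2}{F^2}-C^2F(-F'\varphi')_+.
\end{equation}

Both expressions are positive on \([0,\pi]\). For \(\theta\le\pi/2\), the subtracted terms vanish. Suppose that \(\theta\ge\pi/2\). In the first expression, \(\varphi''=0\) unless \(\Lambda F^2\le1\). In that region \(N^2\le2\) and \(|\varphi''|\le2K\sqrt\Lambda\), so the expression is at least
\[
 \frac{1+\Lambda}4-\frac{C^2K}{\sqrt\Lambda}>0.
\]
Since \(N\le\sqrt{1+\Lambda}\), the second expression is at least
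\[
 \frac{1+\Lambda}{N^2}-\frac{C^2K}N\ge\frac{\sqrt{1+\Lambda}-C^2K}N>0.
\]
We can therefore fix \(\eps<\eps_0\) such that \(g(r_\tau,0)\) is positively curved for every \(\tau\in[0,1]\).

\begin{proof}[Proof of Theorem~\ref{thm:isotopy}]
Increasing \(\Lambda\) from zero joins \(g_0\) to \(g_B\) through positively curved metrics. For constant \(r\), the metric \(g(r,0)\) is positively curved by \eqref{eq:coefficients}. It is a Cheeger deformation~\cite{Ch} of \(g_B\): its inverse is an affine function of \(r^{-2}\), equal to \(g_B^{-1}\) at \(r^{-2}=0\). This joins \(g_B\) to \(g(r_0,0)\), and the path \(g(r_\tau,0)\) continues to \(g(r_1,0)\).

Now consider \(g(r_1,t)\) for \(t\in[0,1]\). On the cap it is positively curved by Lemma~\ref{lem:HLY} and O'Neill's formula. On \(\{\theta>\pi/4\}\) it equals \(g(r_1,0)\). By \eqref{eq:gauge}, this path ends at \(\sigma_\beta^*g(r_1,0)\). The pullback by \(\sigma_\beta\) of the previous paths, traversed backwards, leads from there to \(\sigma_\beta^*g_0\). Reparametrizing the pieces makes the concatenation smooth.
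\end{proof}

\section{Positive closures and the main theorems}\label{sec:proofs}

\subsection{Projective spaces}

\begin{proposition}\label{prop:projective}
If \(\Phi\) is a positive fibrewise diffeomorphism of \(S(\nu_a)\), then \(M(\Phi)\) admits positive sectional curvature.
\end{proposition}

\begin{proof}
Let \(\gamma_t\) be a positively curved path from the round vertical metric to its pullback by \(\Phi\). Take \(\Gamma=S^1\) and \(E=A\times S(W)\). For \(z\ne0\), the map \(w\mapsto[z/|z|,w]\) identifies the fibre over \(z\) with the fibre of \(S(\nu_a)\) over \([z]\). Give this fibre the metric \(\gamma_{t(|z|)}\), where \(t:[0,\infty)\to[0,1]\) is smooth, zero on \([0,\frac14]\) and one on \([\frac12,\infty)\). Near \(z=0\) this is the constant round metric, so it extends smoothly. Over \(\{|z|>\frac12\}\), the map \(\Phi\) gives an equivariant isometric trivialization.

These data form a positive family. The circle acts freely on its closure, with quotient \eqref{eq:model}. Theorem~\ref{thm:families} and O'Neill's formula give the required metric.
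\end{proof}

The proof applies equally to linear subspaces of any dimension and of real codimension at least three in real, complex or quaternionic projective space.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:models} gives the assertions about diffeomorphism types, and presents each manifold as \(M(\sigma_\beta)\). The map \(\sigma_\beta\) is positive by Theorem~\ref{thm:isotopy}. Apply Proposition~\ref{prop:projective}.
\end{proof}

\subsection{Homotopy spheres}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
The positive diffeomorphisms form a group, so \(\Theta_n^+\) is a subgroup. A path in \(\cR^+(S^{n-1})\) from \(g_0\) to \(\sigma^*g_0\) is a positive family over \(A=\Rr\), trivialized by the identity at one end and by \(\sigma\) at the other. Its closure is \(D^n\cup_\sigma D^n\), which is positively curved by Theorem~\ref{thm:families}. Statement (i) is Theorem~\ref{thm:isotopy} over a point.

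For (ii), we may assume that \(p\ge1\). Choose a smooth homotopy \(\gamma_{z,t}\in\cR^+(S^k)\) from \(g_0\) to \(\phi_z^*g_0\). After rescaling \(\Rr^p\), both \(\phi\) and the homotopy are trivial for \(|z|\ge\frac12\). Let \(\bar\gamma^t\) be the extension of these metrics to \(E=\Rr^p\times S^k\) by zero on the first factor. Put \(\Psi(z,y)=(z,\phi_z(y))\) and
\[
 \gamma^t=\bar\gamma^t+t\,(\Psi^*\bar\gamma^0-\bar\gamma^1).
\]
The second term vanishes on pairs of vertical vectors and for \(|z|\ge\frac12\). Thus the tensors \(\gamma^t\) are admissible, and \(\gamma^1=\Psi^*\gamma^0\).

Proposition~\ref{prop:thin} gives a path \(g^t\) of positively curved metrics on \(\widehat E=S^{p+k}\). The metric \(g^0\) is that of an ellipsoid, and is joined to \(g_0\) through ellipsoids. By \eqref{eq:metric}, we have \(g^1=\Psi_L^*g^0\), where
\[
 \Psi_L(x,y)=(x,\phi_{\vartheta_L(x)}(y)).
\]
Hence \(\Psi_L\) is positive. It has compact support in \(B\times\Rr^k\), where it is conjugate to \(\Psi\). Its twisted sphere is therefore the Gromoll sphere of \(\phi\), up to orientation.

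Finally, represent an element of \(\Theta_n^+\) by a positive \(\sigma\in\Diff_c(\Rr^{n-1})\), and an element of \(\pi_p\mathrm{SO}(n-1)\) by a compactly supported map \(z\mapsto c_z\). Up to sign, their Milnor--Munkres--Novikov pairing is the Gromoll sphere of
\[
 \phi_z=c_z\,\sigma\,c_z^{-1}\sigma^{-1};
\]
see~\cite{La}. Let \(\gamma_t\) join \(g_0\) to \(\sigma^*g_0\) in \(\cR^+(S^{n-1})\). Each \(c_z\) preserves \(g_0\), so
\[
 (z,t)\longmapsto(\sigma^{-1})^*(c_z^{-1})^*\gamma_t
\]
is a free homotopy on \(S^p=\Rr^p\cup\{\infty\}\) from a constant map to \(z\mapsto\phi_z^*g_0\). A freely null-homotopic map of a sphere is trivial in the based homotopy group, so (ii) applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Br}
G.~Brumfiel, \emph{Homotopy equivalences of almost smooth manifolds}, Comment. Math. Helv. \textbf{46} (1971), 381--407.

\bibitem{Ch}
J.~Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Differential Geom. \textbf{8} (1973), 623--628.

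\bibitem{CDN}
Z.~Chen, S.~Deng, and J.~Ni, \emph{Positive sectional curvature on all smooth 13-spheres}, preprint, arXiv:2611.10535 (2026).

\bibitem{CDNZ}
Z.~Chen, S.~Deng, J.~Ni, and H.~Zhang, \emph{Positive sectional curvature on homotopy nine-spheres}, preprint, arXiv:2610.03298 (2026).

\bibitem{DHZ}
S.~Deng, Z.~Hu, and H.~Zhang, \emph{Positive sectional curvature and non-isometric circle actions on a family of eleven-spheres}, preprint, arXiv:2609.32680 (2026).

\bibitem{DPR}
C.~Dur\'an, T.~P\"uttmann, and A.~Rigas, \emph{An infinite family of Gromoll--Meyer spheres}, Arch. Math. (Basel) \textbf{95} (2010), 269--282.

\bibitem{Even}
\emph{Exotic spheres with positive sectional curvature in infinitely many even dimensions}, preprint, arXiv:2612.23477 (2026).

\bibitem{FGKO}
F.~T.~Farrell, Z.~Gang, D.~Knopf, and P.~Ontaneda, \emph{Sphere bundles with \(1/4\)-pinched fiberwise metrics}, Trans. Amer. Math. Soc. \textbf{369} (2017), 6613--6630.

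\bibitem{GG1}
F.~Galaz-Garc\'ia, \emph{Positive sectional curvature on the exotic \(8\)-sphere and order-three homotopy \(10\)-spheres}, preprint, arXiv:2609.38126 (2026).

\bibitem{GG2}
F.~Galaz-Garc\'ia, \emph{Positive sectional curvature on exotic spheres in infinitely many dimensions}, preprint, arXiv:2610.31528 (2026).

\bibitem{Gr}
D.~Gromoll, \emph{Differenzierbare Strukturen und Metriken positiver Kr\"ummung auf Sph\"aren}, Math. Ann. \textbf{164} (1966), 353--371.

\bibitem{GL}
M.~Gromov and H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. (2) \textbf{111} (1980), 423--434.

\bibitem{HLY}
Y.-H.~He, Z.~Liu, and S.-T.~Yau, \emph{Positive sectional curvature on all smooth 7-spheres}, preprint, arXiv:2609.29426 (2026).

\bibitem{HM}
M.~W.~Hirsch and B.~Mazur, \emph{Smoothings of piecewise linear manifolds}, Ann. of Math. Stud. 80, Princeton Univ. Press, 1974.

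\bibitem{Hit}
N.~Hitchin, \emph{Harmonic spinors}, Adv. Math. \textbf{14} (1974), 1--55.

\bibitem{Ka}
R.~Kasilingam, \emph{Smooth structures on \(\CP^m\) for \(5\le m\le8\)}, preprint.

\bibitem{KM}
M.~A.~Kervaire and J.~Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. (2) \textbf{77} (1963), 504--537.

\bibitem{KS}
R.~C.~Kirby and L.~C.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, Princeton Univ. Press, 1977.

\bibitem{La}
T.~C.~Lawson, \emph{Remarks on the pairings of Bredon, Milnor, and Milnor--Munkres--Novikov}, Indiana Univ. Math. J. \textbf{22} (1973), 833--843.

\bibitem{LLY}
K.~Liu, Z.~Liu, and S.-T.~Yau, \emph{Strongly positively curved homotopy spheres from quaternionic gluing}, preprint, arXiv:2612.01142 (2026).

\bibitem{MM}
I.~Madsen and R.~J.~Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Stud. 92, Princeton Univ. Press, 1979.

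\bibitem{ON}
B.~O'Neill, \emph{The fundamental equations of a submersion}, Michigan Math. J. \textbf{13} (1966), 459--469.

\bibitem{Pe}
G.~Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison Geometry, MSRI Publ. 30, Cambridge Univ. Press, 1997, 157--163.

\bibitem{Sp}
L.~D.~Speran\c{c}a, \emph{Pulling back the Gromoll--Meyer construction and models of exotic spheres}, Proc. Amer. Math. Soc. \textbf{144} (2016), 3181--3196.

\bibitem{Zh}
W.~Zhang, \emph{Spin\({}^c\)-manifolds and Rokhlin congruences}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{317} (1993), 689--692.

\end{thebibliography}
\end{document}
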